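\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\I}{{\mathcal I}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{An interaction Morawetz estimate and non-radiative solutions of defocusing wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study large solutions of defocusing wave equations without symmetry. In every dimension $d\geq 4$ we prove the interaction Morawetz estimate $\||\nabla|^{(5-d)/4}u\|_{L^4_{t,x}}\leq C_dE^{1/2}$, with a constant independent of the non-linearity. It gives spacetime bounds for the energy-critical equation that are polynomial in the energy $E$ and that coincide with the linear Strichartz estimate when $d=4,5$. It also gives global regularity for a logarithmically supercritical equation. In dimension 3 we prove that every $R$-weakly non-radiative solution of the defocusing quintic equation satisfies $\iint u^6\leq 6RE$. Hence its only non-radiative solution is zero.
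\end{abstract}

\section{Introduction}

\subsection{Background and main topics}

\paragraph{Defocusing wave equations} We consider real solutions of
\begin{equation}\label{nlw}
 \partial_t^2u-\Delta u+f(u)=0,\qquad (x,t)\in\R^d\times\R.
\end{equation}
Let $F(z)=\int_0^zf$. We call $f$ \emph{defocusing} if it is locally Lipschitz and
\[
 zf(z)\geq 2F(z)\geq 0,\qquad z\in\R.
\]
This covers all powers $|z|^{a-1}z$ with $a\geq1$ and their sums, in particular Klein--Gordon and energy-supercritical equations. The energy and the momentum are
\[
 E=\int_{\R^d}\Big(\frac12|\nabla_{t,x}u|^2+F(u)\Big)dx,\qquad P=-\int_{\R^d}u_t\nabla u\,dx.
\]

\paragraph{Non-radiative solutions} Given $R\geq0$, a solution is \emph{$R$-weakly non-radiative} if
\[
 \lim_{t\to\pm\infty}\int_{|x|>R+|t|}|\nabla_{t,x}u(x,t)|^2dx=0,
\]
and \emph{non-radiative} if this holds with $R=0$. Such solutions are central to the channel of energy method of Duyckaerts-Kenig-Merle \cite{dkm12,dkm13}. Li-Shen-Wang-Wei \cite{lsww} described their behaviour near spatial infinity for energy-critical equations in $\R^3$, without symmetry. Later Collot-Duyckaerts-Kenig-Merle \cite{cdkm} classified the radial ones near infinity, and C\^ote-Laurent \cite{cl} showed that the small non-radial ones form a manifold.

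The non-radial results just mentioned are perturbative. The argument of \cite{lsww} bounds a Strichartz norm by a radiation field, and does so in a region where the solution is close to a free wave. Two questions about large solutions remain. How large can a solution be, given its radiation? Can a non-zero solution be non-radiative?

\paragraph{Spacetime bounds of large solutions} For the defocusing energy-critical equation, $f(u)=|u|^{4/(d-2)}u$, solutions are global and radiate all their energy \cite{grillakis,ss,bs,bg,nakanishi}. The first question therefore asks for a bound on the Strichartz norms in terms of $E$. The existence of some bound was proved by compactness in Bahouri-G\'erard \cite{bg} and by induction on the energy in Nakanishi \cite{nakanishi}. For radial data the inequality of Morawetz \cite{morawetz} gives a polynomial bound, see Ginibre-Soffer-Velo \cite{gsv}. Without symmetry, the best explicit bound we know is exponential.

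\begin{proposition}[Tao \cite{tao06}]\label{taobound}
If $d=3$ and $f(u)=u^5$, then $\|u\|_{L^4_tL^{12}_x}\leq C(1+E)^{CE^{105/2}}$.
\end{proposition}

\noindent The Morawetz inequality only detects concentration near one line in spacetime. For Schr\"odinger equations this defect is removed by the translation-invariant interaction Morawetz estimate of Colliander-Keel-Staffilani-Takaoka-Tao \cite{ckstt}, extended to higher dimensions in \cite{tvz,visan}. To our knowledge no such estimate was available for non-linear wave equations, and no polynomial bound was known for general data in any dimension.

\paragraph{Goals of this work} Our main result, proved in Section \ref{sec:morawetz}, is the estimate
\begin{equation}\label{main}
 \big\||\nabla|^{\frac{5-d}{4}}u\big\|_{L^4_{t,x}}\leq C_dE^{1/2},\qquad d\geq4,
\end{equation}
for every defocusing $f$. Section \ref{sec:large} contains three consequences.
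\begin{itemize}
\item All finite-energy solutions of the energy-critical equation satisfy
\begin{equation}\label{poly}
 \iint_{\R^d\times\R}|u|^{\frac{2(d+1)}{d-2}}dxdt\lesssim
 \begin{cases}E^{\frac{d+1}{d-2}},&d=4,5;\\ E^{\frac{d+1}{d-2}}+E^{d-3},&d\geq6.\end{cases}
\end{equation}
\item For $d=4,5$ this norm is controlled by the angular spread of the radiation field, with no smallness assumption.
\item For $d=4$ and $f(u)=u^3\log^{1/2}(2+u^2)$, smooth compactly supported data lead to global smooth solutions that scatter.
\end{itemize}
In Section \ref{sec:3d} we answer the second question for the defocusing quintic equation in $\R^3$. The asymptotic estimates of \cite{lsww} are the starting point of that proof.

We do not obtain \eqref{main} or a polynomial bound in dimension 3, and we prove nothing about focusing equations.

\paragraph{Main idea} We use a family of parallel null hyperplanes as time slices. It has been known in physics since Dirac \cite{dirac} and Susskind \cite{susskind} that relativistic dynamics then has a Galilean symmetry in the $d-1$ transverse variables. After integration along the null generators, \eqref{nlw} yields mass and momentum laws of Schr\"odinger type, to which we apply the two-particle functional of \cite{ckstt,tvz}. Unlike in the Schr\"odinger case, the dispersive part of the stress involves a density different from the mass. So we need $\Delta^2|y|\leq0$ in $\R^{d-1}$, which holds exactly when $d\geq4$.

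\section{The interaction Morawetz estimate}\label{sec:morawetz}

In this section and the next we write
\[
 q=\frac{2(d+1)}{d-2},\qquad \sigma=\frac{5-d}{4},\qquad \beta=\frac{d-4}{4},\qquad n=d-1.
\]
The Riesz potential on $\R^n$ is denoted by $\I_\alpha=|\nabla_y|^{-\alpha}$, with $\I_0$ the identity. All implicit constants in this section depend only on $d$.

\begin{theorem}\label{thm:main}
Let $d\geq4$ and let $f$ be defocusing. Let $u\in C(I;H^1)\cap C^1(I;L^2)$ solve \eqref{nlw} on an interval $I$ with compactly supported initial data. Assume that $f$ is globally Lipschitz, or that $u$ is bounded on $\R^d\times J$ for every compact $J\subset I$. Then
\[
 \||\nabla|^\sigma u\|_{L^4(\R^d\times I)}\leq C_dE^{1/2}.
\]
If $d=4,5$, we also have $\|u\|_{L^q(\R^d\times I)}\leq C_dE^{1/2}$.
\end{theorem}

\paragraph{Proof} For $d=5$ the two assertions are the same. For $d=4$ the second follows from the first by the H\"older and Sobolev inequalities:
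\begin{equation}\label{d4}
 \|u\|_{L^5_{t,x}}\leq\|u\|_{L^4_tL^{16/3}_x}^{4/5}\|u\|_{L^\infty_tL^4_x}^{1/5}\lesssim\||\nabla|^{1/4}u\|_{L^4_{t,x}}^{4/5}\|\nabla u\|_{L^\infty_tL^2_x}^{1/5}.
\end{equation}
Define the truncations
\begin{equation}\label{trunc}
 f_N(z)=f(z)\quad(|z|\leq N),\qquad f_N(z)=\frac{f(\pm N)}{\pm N}\,z\quad(\pm z>N),
\end{equation}
with primitives $F_N$. They are globally Lipschitz. They are also defocusing, because $zf_N-2F_N$ is constant on each half line $\pm z\geq N$. If $|u|\leq N$ on $\R^d\times J$, then $u$ agrees there with the global solution for $f_N$, which has the same energy.

We may therefore assume that $f$ is globally Lipschitz, $I=\R$ and $E>0$. The energy is then conserved, and $u$ is supported in a set $|x|\leq R+|t|$. Step one derives conservation laws on null hyperplanes, Step two proves a monotonicity formula, and Step three converts it into the spacetime estimate.

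\paragraph{Step one} Fix $\eta\in C_c^\infty(\R)$ with $0\leq\eta\leq1$ and $\int|\eta'|\leq2$. Let $w$ be a spacetime mollification of $u$, and set
\[
 g=\partial_t^2w-\Delta_xw+f(w),\qquad e=\tfrac12|\nabla_{t,x}w|^2+F(w).
\]
Since $f$ is Lipschitz, $g\to0$ in $L^2_x$ locally uniformly in $t$ as the mollification parameter tends to zero. For small values of that parameter we thus have
\begin{equation}\label{moll}
 \sup_{t\in\operatorname{supp}\eta}\int e\,dx\leq2E,\qquad \int\eta(t)\|g(t)\|_{L^2}dt\leq E^{1/2}.
\end{equation}

Write $x=(y,x_d)$ with $y\in\R^n$, and let $s=t-x_d$. We work in the coordinates $(t,s,y)$, in which $dx=ds\,dy$ for fixed $t$. Let $U$ denote $w$ and let $V$ denote $w_t-w_{x_d}$, both expressed in these coordinates. In Steps one and two, $\nabla$, $\dv$ and $\Delta$ act on $y$ only. We have
\begin{equation}\label{nulleq}
 U_t=w_t+w_{x_d},\qquad 2U_s=V-U_t,\qquad V_t=\Delta U-f(U)+g.
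\end{equation}
Define the following compactly supported functions of $(s,y)$:
\begin{gather*}
 \rho=\int\eta U_t^2dt,\qquad j=-\int\eta U_t\nabla U\,dt,\qquad K=\int\eta\,\nabla U\otimes\nabla U\,dt,\\
 m=\int\eta U^2dt,\qquad \Pi=\int\eta\Big(\frac12Uf(U)-F(U)\Big)dt\geq0.
\end{gather*}
We also put $e_+=\frac12U_t^2+\frac12|\nabla U|^2+F(U)$, so that $0\leq e_+\leq2e$.

By \eqref{nulleq},
\[
 \partial_s(U_t^2)=U_t(V_t-U_{tt})=\dv(U_t\nabla U)-\partial_te_++gU_t.
\]
Multiplying by $\eta$ and integrating in $t$ gives the mass law
\begin{equation}\label{mass}
 \partial_s\rho+\dv j=b_0,\qquad b_0=\int(\eta'e_++\eta gU_t)\,dt.
\end{equation}
Again by \eqref{nulleq},
\begin{align*}
 -2\partial_s(U_t\nabla U)&=U\nabla V_t-V_t\nabla U-\partial_t\big[\nabla(UV)-(V+U_t)\nabla U\big],\\
 U\nabla V_t-V_t\nabla U&=\tfrac12\nabla\Delta(U^2)-2\dv(\nabla U\otimes\nabla U)-\nabla\big(Uf(U)-2F(U)\big)+\nabla(gU)-2g\nabla U.
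\end{align*}
This gives the momentum law
\begin{equation}\label{momentum}
 \partial_sj+\dv K+\nabla\Big(\Pi-\frac14\Delta m\Big)=b+\nabla c,
\end{equation}
where
\[
 b=-\int\Big(\eta'\,\frac{V+U_t}{2}+\eta g\Big)\nabla U\,dt,\qquad c=\frac12\int(\eta'V+\eta g)\,U\,dt.
\]

Next we bound the right hand sides. The Cauchy--Schwarz inequality and \eqref{moll} give
\begin{equation}\label{bbound}
 \iint(|b_0|+|b|)\,dyds\lesssim E.
\end{equation}
Since $n\geq3$, Hardy's inequality in $y$ gives
\begin{equation}\label{cbound}
 \int\Big(\sup_{y'}\int\frac{|c(s,y)|}{|y-y'|}dy\Big)ds\lesssim\iint\big(|\eta'|\|V\|_{L^2_y}+\eta\|g\|_{L^2_y}\big)\|\nabla U\|_{L^2_y}\,dsdt\lesssim E.
\end{equation}
Finally, the local energy identity in the new coordinates is
\[
 \partial_te+\partial_se_+=\dv(w_t\nabla U)+gw_t,\qquad w_t=(V+U_t)/2.
\]
Hence $\frac{d}{ds}\iint\eta e_+\,dtdy=\iint(\eta'e+\eta gw_t)\,dtdy$, and the right hand side has $L^1_s$ norm $O(E)$. Since $U_t^2+|U_t\nabla U|\leq3e_+$, we conclude that
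\begin{equation}\label{flux}
 \sup_s\int(\rho+|j|)\,dy\lesssim E.
\end{equation}

\paragraph{Step two} Let $a(y)=|y|$ and
\[
 M(s)=\iint\nabla a(y-y')\cdot j(s,y)\,\rho(s,y')\,dydy'.
\]
Below, the derivatives of $a$ are evaluated at $y-y'$, and a prime on a density means evaluation at $y'$. The identities \eqref{mass} and \eqref{momentum} give
\begin{align}
 \frac{dM}{ds}={}&\iint\big(\rho'\tr(\nabla^2a\,K)-j\cdot\nabla^2a\,j'\big)+\iint\Delta a\,\Pi\rho'-\frac14\iint\Delta^2a\,m\rho'\nonumber\\
 &+\iint\big(\nabla a\cdot(b\rho'+jb_0')-\Delta a\,c\rho'\big).\label{Mprime}
\end{align}
The integrations by parts are justified because $\rho,j,K,m$ are smooth and compactly supported. In the sense of distributions,
\[
 \nabla^2a\geq0,\qquad\Delta a=\frac{n-1}{|y|},\qquad-\Delta^2a=\begin{cases}8\pi\delta,&n=3;\\(n-1)(n-3)|y|^{-3},&n\geq4.\end{cases}
\]

For every symmetric matrix $B\geq0$, the Cauchy--Schwarz inequality in $t$ gives $j\cdot Bj\leq\rho\tr(BK)$. Therefore
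\[
 j\cdot Bj'\leq\big(\rho\tr(BK)\,\rho'\tr(BK')\big)^{1/2}\leq\tfrac12\rho'\tr(BK)+\tfrac12\rho\tr(BK').
\]
Since $\nabla^2a$ is even, the first term of \eqref{Mprime} is non-negative. The second is non-negative because $\Pi\geq0$. By \eqref{bbound}, \eqref{cbound} and \eqref{flux}, the last term has $L^1_s$ norm $O(E^2)$. Since $M$ has compact support, integration in $s$ yields
\[
 \int\iint(-\Delta^2a)\,m\rho'\,dydy'ds\lesssim E^2.
\]

Put $h=(\rho m)^{1/2}$. Then $m\rho'+m'\rho\geq2hh'$. Moreover $-\Delta^2a$ is a positive multiple of the kernel of $\I_{n-3}=\I_{2\beta}\I_{2\beta}$. Thus
\begin{equation}\label{nullestimate}
 \int_\R\|\I_{2\beta}h(s,\cdot)\|_{L^2(\R^n)}^2ds\lesssim E^2.
\end{equation}

We now remove the mollification. The densities $\rho$ and $m$ converge in $L^1_{s,y}$, hence almost everywhere along a subsequence, so Fatou's lemma preserves \eqref{nullestimate}. Then we let $\eta$ increase to 1. From now on $U$ denotes $u$ itself in the coordinates $(t,s,y)$, and \eqref{nullestimate} holds with
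\[
 h(s,y)=\|U(\cdot,s,y)\|_{L^2(\R)}\|U_t(\cdot,s,y)\|_{L^2(\R)},
\]
where $0\cdot\infty=0$.

\paragraph{Step three} We use two facts from harmonic analysis, proved in the Appendix. Let $(\tau,\xi)$ be the variables dual to $(t,x)$. For $\omega\in\mathcal D=\{\pm e_1,\dots,\pm e_d\}$ put
\[
 k_\omega=\tau+\omega\cdot\xi,\qquad\xi_\omega=\xi-(\omega\cdot\xi)\omega.
\]

\begin{lemma}\label{riesz}
Every measurable $h\geq0$ on $\R^n$ satisfies $\|\I_\beta(h^{1/2})\|_{L^4}^2\lesssim\|\I_{2\beta}h\|_{L^2}$.
\end{lemma}

\begin{lemma}\label{multiplier}
There are Fourier multipliers $\mu_\omega$, bounded on $L^{4/3}(\R^{d+1})$, such that
\[
 |\xi|^\sigma=\sum_{\omega\in\mathcal D}|k_\omega|^{1/4}|\xi_\omega|^{-\beta}\mu_\omega(\tau,\xi).
\]
Each $\mu_\omega$ is smooth where $\xi_\omega\neq0$ and is supported where $|k_\omega|\gtrsim|(\tau,\xi)|$.
\end{lemma}

Let $T_\omega$ be the operator with symbol $|k_\omega|^{1/4}|\xi_\omega|^{-\beta}$. We claim that
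\begin{equation}\label{dual}
 |\langle u,T_\omega\psi\rangle|\lesssim E^{1/2}\|\psi\|_{L^{4/3}}\qquad\text{if }\ \hat\psi\in C_c^\infty(\{k_\omega\neq0,\ \xi_\omega\neq0\}).
\end{equation}
By rotation we may take $\omega=e_d$. Then $T_\omega=|\partial_t|^{1/4}\I_\beta$ in the coordinates $(t,s,y)$. For almost every $(s,y)$ we have
\[
 \Big|\int U\,|\partial_t|^{1/4}\I_\beta\psi\,dt\Big|\lesssim h^{1/2}\|\I_\beta\psi\|_{L^{4/3}_t}.
\]
Indeed, if $U$ is constant in $t$, the left hand side vanishes. Otherwise $h<\infty$ implies $U\in H^1(\R_t)$, and the Sobolev inequality gives $\||\partial_t|^{1/4}U\|_{L^4_t}\lesssim\|U\|_{\dot H^{1/2}_t}\leq h^{1/2}$.

The kernel of $\I_\beta$ is non-negative and even. So Minkowski's inequality gives
\[
 |\langle u,T_\omega\psi\rangle|\lesssim\iint\I_\beta(h^{1/2})\,\|\psi\|_{L^{4/3}_t}\,dyds\leq\|\I_\beta(h^{1/2})\|_{L^4_{s,y}}\|\psi\|_{L^{4/3}}.
\]
Lemma \ref{riesz} and \eqref{nullestimate} now prove \eqref{dual}.

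Let $\mathcal S_0$ be the space of functions $\varphi$ such that $\hat\varphi$ is smooth and compactly supported in the set where all $\xi_\omega\neq0$. Applying \eqref{dual} to $\psi=\mu_\omega(D)\varphi$ and summing over $\omega$, we obtain
\[
 |\langle|\nabla|^\sigma u,\varphi\rangle|\lesssim E^{1/2}\|\varphi\|_{L^{4/3}},\qquad\varphi\in\mathcal S_0.
\]
By the Sobolev inequality, $|\nabla|^\sigma u\in L^\infty_tL^l_x$ with $l=4d/(d+1)$. The space $\mathcal S_0$ is dense in $L^{4/3}_{t,x}\cap L^1_tL^{l'}_x$, because a smooth Fourier cut-off to $|\xi_\omega|\leq\varepsilon$ tends strongly to zero, as $\varepsilon\to0$, on both $L^{4/3}(\R^d)$ and $L^{l'}(\R^d)$. The last inequality therefore holds for all test functions, and Theorem \ref{thm:main} follows by duality. \qed

\section{Large solutions in dimensions $d\geq4$}\label{sec:large}

\subsection{Preliminary results}

\paragraph{Strichartz estimates} Let $p=2(d+1)/(d-1)$. If $\partial_t^2v-\Delta v=g$ on an interval $J\ni t_0$, then (see \cite{gv})
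\begin{equation}\label{str}
 \|\nabla_{t,x}v\|_{L^\infty_tL^2_x}+\||\nabla|^{1/2}v\|_{L^p_{t,x}}\lesssim\|\nabla_{t,x}v(t_0)\|_{L^2}+\||\nabla|^{1/2}g\|_{L^{p'}_{t,x}}.
\end{equation}
The last norm may be replaced by $\|g\|_{L^1_tL^2_x}$. For zero initial data we also have $\|v\|_{L^p_{t,x}}\lesssim\|g\|_{L^{p'}_{t,x}}$.

We say that $f$ has \emph{critical growth} if $f(0)=0$ and
\[
 |f(z_1)-f(z_2)|\leq C(|z_1|+|z_2|)^{\frac4{d-2}}|z_1-z_2|.
\]
For such $f$, the fractional chain rule \cite{cw,taylor} gives
\begin{equation}\label{chain}
 \||\nabla|^{1/2}f(v)\|_{L^{p'}_{t,x}}\lesssim\|v\|_{L^q_{t,x}}^{\frac4{d-2}}\||\nabla|^{1/2}v\|_{L^p_{t,x}}.
\end{equation}

\paragraph{Radiation fields} Let $d\geq3$. A finite-energy free wave $v$ has radiation fields $G_\pm\in L^2(\R\times\Sp^{d-1})$, see \cite{dkm19,lsww}. As $t\to\pm\infty$, the functions
\[
 r^{\frac{d-1}2}v_t(r\theta,t)-G_\pm(r\mp t,\theta),\qquad r^{\frac{d-1}2}v_r(r\theta,t)\pm G_\pm(r\mp t,\theta)
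\]
tend to zero in $L^2(drd\theta)$, and the angular part of $\nabla v$ tends to zero in $L^2(\R^d)$. Each map $(v,v_t)|_{t=0}\mapsto\sqrt2\,G_\pm$ is a bijective isometry from $\dot H^1\times L^2$. A solution \emph{scatters} if it approaches a free wave in $\dot H^1\times L^2$ in each time direction. Its radiation fields are then defined to be those of these two free waves.

\subsection{Energy-critical equations}

For the pure power, existence and scattering are classical. The bounds are the new part of the next theorem, but its proof does not use the classical results.

\begin{theorem}\label{thm:critical}
Let $d\geq4$ and let $f$ be defocusing with critical growth. For all initial data in $\dot H^1\times L^2$, equation \eqref{nlw} has a unique solution with $(u,u_t)\in C(\R;\dot H^1\times L^2)$ and $u\in L^q_{loc}(\R;L^q)$. It conserves $E$ and $P$, scatters, and satisfies \eqref{main} and \eqref{poly}.
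\end{theorem}

\begin{proof}
Approximate the data in $\dot H^1\times L^2$ by $(u_{0,k},u_{1,k})\in C_c^\infty$. Choose $N_k\to\infty$ with $N_k\geq\|u_{0,k}\|_{L^\infty}$, and let $u_k$ be the global solution for the truncation $f_{N_k}$ in \eqref{trunc}. These truncations have critical growth, uniformly in $k$. The energies and momenta satisfy $E_k\to E$ and $P_k\to P$.

For a bounded interval $J$, let $X(J)$ be the left hand side of \eqref{str} for $v=u_k$. It is finite, since $f_{N_k}(u_k)\in L^1(J;L^2)$. Let $W(J)=\||\nabla|^\sigma u_k\|_{L^4(\R^d\times J)}$. We have
\begin{equation}\label{interp}
 \|u_k\|_{L^q(\R^d\times J)}\lesssim W(J)^\gamma X(J)^{1-\gamma},\qquad\gamma=\begin{cases}4/5,&d=4;\\2/(d-3),&d\geq5.\end{cases}
\end{equation}
For $d=4$ this is \eqref{d4}. For $d\geq5$ it follows by interpolation, since
\[
 \frac1q=\frac\gamma4+\frac{1-\gamma}p,\qquad\gamma\sigma+\frac{1-\gamma}2=0.
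\]
Together with \eqref{str} and \eqref{chain} this gives
\[
 X(J)\lesssim E_k^{1/2}+\big(W(J)^\gamma X(J)^{1-\gamma}\big)^{\frac4{d-2}}X(J).
\]
By a continuity argument there is $\varepsilon>0$, independent of $k$ and $J$, such that
\[
 W(J)^\gamma E_k^{(1-\gamma)/2}\leq\varepsilon\quad\Longrightarrow\quad X(J)\lesssim E_k^{1/2},\quad\|u_k\|_{L^q(\R^d\times J)}\lesssim\min(1,E_k^{1/2}).
\]
Theorem \ref{thm:main} says that $W(\R)^4\lesssim E_k^2$. Every bounded interval can therefore be cut into $O(1+E_k^{2/\gamma})$ intervals of this kind. Summing, we find that $X(\R)$ is bounded uniformly in $k$ and that
\[
 \|u_k\|_{L^q(\R^d\times\R)}^q\lesssim E_k^{q/2}+E_k^{2/\gamma}.
\]
Here $2/\gamma=q/2$ if $d=4,5$, and $2/\gamma=d-3$ if $d\geq6$.

Along a subsequence, $u_k\to u$ in $C_{loc}(\R;L^2_{loc})$, and $(u_k,\partial_tu_k)$ converges weakly in $\dot H^1\times L^2$ at every time. The functions $f_{N_k}(u_k)$ are bounded in $L^\infty_tL^{2d/(d+2)}_x$, so they converge to $f(u)$ in $L^1_{loc}$. Thus $u$ solves \eqref{nlw} with the given data and inherits \eqref{main}, \eqref{poly} and the bound on $X(\R)$. By \eqref{chain}, $|\nabla|^{1/2}f(u)\in L^{p'}(\R^d\times\R)$. Then \eqref{str} shows that $u$ is continuous in the energy space and scatters.

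Let $\tilde u$ be another solution in the stated class with the same data. On bounded intervals $u-\tilde u$ belongs to $L^\infty_t(L^2\cap L^{2d/(d-2)})$, hence to $L^p_{t,x}$, and
\begin{equation}\label{unique}
 \|u-\tilde u\|_{L^p_{t,x}}\lesssim\big(\|u\|_{L^q_{t,x}}+\|\tilde u\|_{L^q_{t,x}}\big)^{\frac4{d-2}}\|u-\tilde u\|_{L^p_{t,x}}.
\end{equation}
Applying this on successive short intervals gives $u=\tilde u$.

By lower semicontinuity, the energy at any time $t$ is at most $E$. Restarting the construction at time $t$ and using uniqueness gives the reverse inequality. No energy is lost in the limit, so $(u_k,\partial_tu_k)$ converges strongly at every time. Hence $P$ is conserved as well.
\end{proof}

\noindent The left hand side of \eqref{poly} can grow at least linearly in $E$, as one sees from many widely separated copies of one compactly supported datum. So polynomial growth cannot be avoided.

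\subsection{Bounds in terms of radiation fields}

\begin{proposition}\label{prop:rad}
Let $d\in\{4,5\}$. Let $u$ be as in Theorem \ref{thm:critical}, with radiation fields $G_\pm$, and put $d\nu_\pm=\big(\int_\R|G_\pm(s,\theta)|^2ds\big)d\theta$. The following estimates hold with constants depending only on $d$.
\begin{itemize}
\item[(a)] For either sign,
\[
 \|u\|_{L^q(\R^d\times\R)}^4\lesssim E^2-|P|^2=\frac12\iint|\theta-\theta'|^2\,d\nu_\pm(\theta)d\nu_\pm(\theta').
\]
In particular, if $G_+$ or $G_-$ vanishes for all $\theta$ outside a cap of radius $\delta$, then $\|u\|_{L^q}\lesssim\delta^{1/2}E^{1/2}$.
\item[(b)] Let $r>0$ and let $E_r$ be the energy of the initial data in $\{|x|>r\}$. Then
\[
 \|u\|_{L^q(\{|x|>r+|t|\})}\lesssim E_r^{1/2}.
\]
\end{itemize}
\end{proposition}

\begin{proof}
(a) The approximations $u_k$ belong to $H^2_{loc}(\R^{d+1})$, by difference quotients, and each is supported in a set $|x|\leq R+|t|$. Theorem \ref{thm:main} therefore applies to their Lorentz transforms. The transform with velocity $\ell$ has the same $L^q$ norm as $u_k$, and its energy is $(E_k-\ell\cdot P_k)/\sqrt{1-|\ell|^2}$. The infimum of this energy over $|\ell|<1$ is $(E_k^2-|P_k|^2)^{1/2}$. Letting $k\to\infty$ proves the inequality.

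Since $u$ scatters, its potential energy tends to zero. Evaluating the conserved quantities as $t\to\pm\infty$ gives $E=\int d\nu_\pm$ and $P=\pm\int\theta\,d\nu_\pm$. This proves the identity.

(b) In $\{|x|<r\}$ replace the data $(u_0,u_1)$ by $(u_0(r^2x/|x|^2),0)$. A change of variables shows that the new data have energy at most $2E_r$. The new solution equals $u$ in $\{|x|>r+|t|\}$, because \eqref{unique} can be restricted to this region by finite speed of propagation. Now apply (a) to the new solution.
\end{proof}

\subsection{A supercritical equation}

In dimension 3, Tao \cite{tao07} proved global regularity for $f(u)=u^5\log(2+u^2)$ with radial data. Without symmetry, Roy \cite{roy} treated a small power of $\log\log$, building on the exponential bound in Proposition \ref{taobound}. Theorem \ref{thm:main} allows a power of a single logarithm without symmetry.

\begin{theorem}\label{thm:log}
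Let $d=4$ and $f(u)=u^3\log^\alpha(2+u^2)$ with $0\leq\alpha\leq1/2$. For all data in $C_c^\infty(\R^4)$, the solution of \eqref{nlw} is global and smooth, and it scatters.
\end{theorem}

\begin{proof}
The function $f$ is defocusing, since $f(z)/z$ is non-negative and increases with $|z|$. Let $[0,T)$ be the maximal forward interval of the smooth solution. For $J\subset[0,T)$ put
\[
 W(J)=\|u\|_{L^4(J;L^{16/3})},\qquad Z(J)=\sum_v\big(\|\nabla_{t,x}v\|_{L^\infty(J;L^2)}+\|v\|_{L^2(J;L^8)}\big),
\]
where $v$ runs over $u,\partial_{x_1}u,\dots,\partial_{x_4}u$. Theorem \ref{thm:main} and the Sobolev inequality give $W([0,T))\lesssim E^{1/2}$.

For every $N\geq2$, each of these functions $v$ satisfies
\[
 |\partial_t^2v-\Delta v|\lesssim\big(u^2(\log N)^{1/2}+|u|^3/N\big)|v|.
\]
By Sobolev embedding, $\|u^3\|_{L^2L^{8/3}}\leq\|u\|_{L^2L^\infty}\|u\|_{L^\infty L^{16/3}}^2\lesssim Z^3$.

Suppose that $\sum_v\|\nabla_{t,x}v\|_{L^2}\leq D$ at the left endpoint of $J$, where $D\geq2$. In $\R^4$, the $L^2_tL^8_x$ norm of a linear wave is bounded by the energy norm of its data and the $L^1_tL^2_x$ norm of its source \cite{kt}. Hence, for an absolute constant $C_0\geq1$,
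\[
 Z(J)\leq C_0D+C_0\big(W(J)^2(\log N)^{1/2}+Z(J)^3/N\big)Z(J).
\]
Take $N=4C_0(3C_0D)^3$. A continuity argument gives an absolute constant $c_0>0$ such that
\[
 W(J)^4\leq c_0/\log D\quad\Longrightarrow\quad Z(J)\leq2C_0D.
\]

Let $D_0\geq2$ bound the initial data in the above sense, and put $D_k=(2C_0)^kD_0$. Choose consecutive intervals $J_k$ with $W(J_k)^4=c_0/\log D_k$ for as long as this is possible. Since $\sum_k1/\log D_k=\infty$, the process stops after finitely many steps, and the implication above also applies to the remaining interval. Thus $Z([0,T))<\infty$.

Interpolating between $L^2_tW^{1,8}_x$ and $L^\infty_tW^{1,4}_x$, we get $u\in L^l([0,T);L^\infty)$ for all $2\leq l<\infty$. The Moser estimate
\[
 \|f(u)\|_{H^k}\lesssim_k(1+\|u\|_{L^\infty})^{k+3}\|u\|_{H^k}
\]
and Gronwall's inequality then show that no Sobolev norm blows up in finite time. So $T=\infty$. Finally, $Z([0,\infty))<\infty$ implies $f(u)\in L^1([0,\infty);L^2)$, which gives scattering. Negative times are treated in the same way.
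\end{proof}

\section{Non-radiative solutions in dimension 3}\label{sec:3d}

In this section we consider
\begin{equation}\label{quintic}
 \partial_t^2u-\Delta u+u^5=0,\qquad(x,t)\in\R^3\times\R.
\end{equation}
This equation is globally well-posed in $\dot H^1\times L^2$, with solutions in $L^5_{loc}L^{10}$, and smooth compactly supported data give smooth solutions \cite{grillakis,ss}.

\subsection{Preliminary results}

\paragraph{Known decay estimates} In $\R^3$ the radiation fields of a free wave satisfy
\begin{equation}\label{reflect}
 G_+(s,\theta)=-G_-(-s,-\theta).
\end{equation}
Let $\|\cdot\|_{Y(r)}$ be the $L^5_tL^{10}_x$ norm on $\{|x|>r+|t|\}$. We use two results from \cite[Section 3]{lsww}, the first of which rests on Li-Shen-Wang \cite{lsw}. Both hold for every $\kappa\in(0,1/5)$.
\begin{itemize}
\item[(A)] If the radiation field $G_+$ of a free wave $v$ is supported in $|s|\leq r_1$, then $\|v\|_{Y(r)}\lesssim(r_1/r)^\kappa\|G_+\|_{L^2}$ for $r\geq r_1$.
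\item[(B)] If $u$ is a weakly non-radiative solution of \eqref{quintic}, then the free wave with the same initial data satisfies $\|G_\pm\|_{L^2(|s|>r)}\lesssim_ur^{-5\kappa}$ for large $r$.
\end{itemize}

\paragraph{The first moment} We also need the following lemma, proved in the Appendix. Put $\|G\|_*^2=\iint(1+|s|)|G|^2dsd\theta$.

\begin{lemma}\label{moment}
\begin{itemize}
\item[(a)] A free wave $v$ with data in $C_c^\infty(\R^3)$ satisfies, at every time $t$,
\[
 \iint s|G_+|^2dsd\theta=-\int_{\R^3}\Big(\frac t2|\nabla_{t,x}v|^2+(x\cdot\nabla v+v)v_t\Big)dx.
\]
\item[(b)] The radiation fields $G_+$ of such waves are dense in $\{G:\|G\|_*<\infty\}$.
\end{itemize}
\end{lemma}

\subsection{Statement and proof}

\begin{theorem}\label{thm:3d}
Let $R\geq0$ and let $u$ be an $R$-weakly non-radiative solution of \eqref{quintic} with energy $E$. Then
\[
 \iint_{\R^3\times\R}u^6\,dxdt\leq6RE.
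\]
In particular, every non-radiative solution of \eqref{quintic} is zero.
\end{theorem}

\noindent The proof shows that the non-linearity increases the first moment of the radiation field. This is a non-linear form of the classical relation between dilations and time delay in scattering theory.

\begin{proof}
For $T\geq0$, let $G^T$ be the forward radiation field of the free wave that has the same data as $u$ at time $T$. Then $\|G^T\|_{L^2}^2\leq E$. Finite speed of propagation and the assumption on $u$ give
\begin{equation}\label{norad}
 2\|G^T\|_{L^2(s>R)}^2\leq\int_{|x|>R+T}|\nabla_{t,x}u(x,T)|^2dx\longrightarrow0,\qquad T\to\infty.
\end{equation}

Fix $\kappa=1/6$. By (B), $\|G^0\|_{L^2(|s|>r)}^2\lesssim r^{-5/3}$, so $\|G^0\|_*<\infty$. By Lemma \ref{moment}(b) there are solutions $u_k$ of \eqref{quintic} with data in $C_c^\infty$ whose corresponding fields $G_k^T$ satisfy $\|G_k^0-G^0\|_*\to0$. By continuous dependence, $u_k\to u$ in the energy space, locally uniformly in time. In particular $G_k^T\to G^T$ in $L^2$ for each $T$.

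Each $u_k$ satisfies the dilation identity
\[
 \frac d{dt}\int_{\R^3}\Big(\frac t2|\nabla_{t,x}u_k|^2+\frac t6u_k^6+(x\cdot\nabla u_k+u_k)\partial_tu_k\Big)dx=-\frac13\int_{\R^3}u_k^6\,dx.
\]
Integrate over $[0,T]$, use Lemma \ref{moment}(a) at both ends, and drop the non-negative term $\frac T6\int u_k^6(x,T)\,dx$. This yields
\begin{equation}\label{delay}
 \iint s|G_k^0|^2dsd\theta+\frac13\int_0^T\!\!\int u_k^6\,dxdt\leq\iint s|G_k^T|^2dsd\theta.
\end{equation}

To pass to the limit we need a uniform bound on the tail $s\to+\infty$. Let $r\geq1$. Split $G_k^0$ into the part $|s|\leq1$, dyadic parts with $1<|s|\leq r$, and the part $|s|>r$. Apply the Strichartz estimate to the last part and (A) to the others. For the free wave $v_k$ with the initial data of $u_k$ we obtain
\[
 \|v_k\|_{Y(r)}\lesssim\Big(\sum_{1\leq2^i\leq r}(2^i/r)^{1/6}2^{-i/2}+r^{-1/2}\Big)\|G_k^0\|_*\lesssim r^{-1/6}.
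\]
The Strichartz estimate and finite speed of propagation give $\|u_k\|_{Y(r)}\leq\|v_k\|_{Y(r)}+C\|u_k\|_{Y(r)}^5$, with the norms restricted to any bounded time interval containing 0. By a continuity argument, $\|u_k\|_{Y(r)}\lesssim r^{-1/6}$ for $r\geq r_0$, where $r_0$ is independent of $k$.

The difference $G_k^T-G_k^0$ is the radiation field generated by the source $-u_k^5$ on $[0,T]$. Its restriction to $s>r$ depends only on the source in $\{|x|>r+t\}$. Therefore
\[
 \|G_k^T-G_k^0\|_{L^2(s>r)}^2\lesssim\|u_k\|_{Y(r)}^{10}\lesssim r^{-5/3},\qquad r\geq r_0.
\]
Since $G_k^0$ converges in $\|\cdot\|_*$, it follows that
\[
 \varepsilon(r):=\sup_{k,\,T\geq0}\iint_{s>r}s|G_k^T|^2dsd\theta\lesssim\sup_k\iint_{s>r}s|G_k^0|^2dsd\theta+r^{-2/3}\longrightarrow0,\qquad r\to\infty.
\]

Split the right hand side of \eqref{delay} into the regions $s\leq R$, $R<s\leq r$ and $s>r$, and let $k\to\infty$. We get
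\[
 \iint s|G^0|^2dsd\theta+\frac13\int_0^T\!\!\int u^6\,dxdt\leq RE+r\|G^T\|_{L^2(s>R)}^2+\varepsilon(r).
\]
Now let $T\to\infty$, using \eqref{norad}, and then let $r\to\infty$. This gives
\[
 \iint s|G^0|^2dsd\theta+\frac13\int_0^\infty\!\!\int u^6\,dxdt\leq RE.
\]
The same inequality applies to $u(x,-t)$. By \eqref{reflect}, time reversal changes the sign of the first term. Adding the two inequalities proves the theorem.
\end{proof}

\section{Appendix}

We prove here the three auxiliary lemmas used above.

\begin{proof}[Proof of Lemma \ref{riesz}]
The case $\beta=0$ is trivial. Otherwise $0<2\beta<n$. Let $\mathcal M_\alpha g(y)=\sup_{r>0}r^{\alpha-n}\int_{B(y,r)}|g|$ be the fractional maximal function. Muckenhoupt-Wheeden \cite[Theorem 1]{mw} proved that $\|\I_\alpha g\|_{L^l}\lesssim\|\mathcal M_\alpha g\|_{L^l}$ for $0<\alpha<n$ and $0<l<\infty$. By the Cauchy--Schwarz inequality and the positivity of $h$,
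\[
 \big(\mathcal M_\beta(h^{1/2})\big)^2\lesssim\mathcal M_{2\beta}h\lesssim\I_{2\beta}h.
\]
It remains to take $\alpha=\beta$, $l=4$ and $g=h^{1/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{multiplier}]
Write $\Xi=(\tau,\xi)$. We have $\max_{\omega\in\mathcal D}|k_\omega|\geq|\tau|+|\xi|/\sqrt d$. Hence there is a smooth partition of unity $\{\chi_\omega\}$ on $\R^{d+1}\setminus\{0\}$, homogeneous of degree zero, with $|k_\omega|\gtrsim|\Xi|$ on the support of $\chi_\omega$. Define
\[
 \mu_\omega=\chi_\omega\Big(\frac{|\Xi|}{|k_\omega|}\Big)^{1/4}\cdot\Big(\frac{|\xi|}{|\Xi|}\Big)^{1/4}\cdot\Big(\frac{|\xi_\omega|}{|\xi|}\Big)^\beta.
\]
The required identity holds because $\sigma=1/4-\beta$. The first factor is smooth and homogeneous of degree zero. Each of the other two is a non-negative power of a quotient $|\Xi'|/|\Xi''|$, where $\Xi'$ and $\Xi''$ are groups of coordinates of $\Xi$ and the first group is contained in the second. Thus $|\Xi^\alpha\partial^\alpha\mu_\omega|\lesssim_\alpha1$ off the coordinate hyperplanes, for every multi-index $\alpha$. The Marcinkiewicz multiplier theorem \cite[Chapter IV]{stein} gives boundedness on $L^{4/3}$.
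\end{proof}

\begin{proof}[Proof of Lemma \ref{moment}]
(a) By the dilation identity for free waves, the integral over $\R^3$ does not depend on $t$. With $\psi=rv$, an integration by parts in $r$ shows that it equals
\[
 \iint\Big(\frac{t+r}4(\psi_t+\psi_r)^2+\frac{t-r}4(\psi_t-\psi_r)^2+\frac t{2r^2}|\nabla_\theta\psi|^2\Big)drd\theta.
\]
For large $t$, the function $\psi$ is supported in $|r-t|\leq C$ by Huygens' principle. The standard decay estimates give $\nabla_\theta\psi=O(1)$ and $\psi_t+\psi_r=O(1/t)$. Moreover $(\psi_t-\psi_r)/2$, evaluated at $r=t+s$, converges to $G_+(s,\theta)$ in $L^2$. So the integral tends to $-\iint s|G_+|^2dsd\theta$ as $t\to\infty$.

(b) Under the Fourier transform in $s$, the norm $\|\cdot\|_*$ becomes equivalent to that of $H^{1/2}(\R;L^2(\Sp^2))$. A point has zero $H^{1/2}$ capacity in $\R$. Hence the functions $G$ with $\hat G\in C_c^\infty((\R\setminus\{0\})\times\Sp^2)$ are dense.

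Up to a constant factor, the radiation field of data $(v_0,v_1)$ is $\partial_s\mathcal Rv_1-\partial_s^2\mathcal Rv_0$, where $\mathcal R$ is the Radon transform. The two terms are odd and even, respectively, under $(s,\theta)\mapsto(-s,-\theta)$. By the Fourier slice theorem, each such $G$ therefore comes from Schwartz data.

Finally, \eqref{reflect} and finite speed of propagation give $\|G_+\|_{L^2(|s|>r)}^2\leq\int_{|x|>r}(|\nabla v_0|^2+|v_1|^2)\,dx$ for all $r\geq0$. Integrating in $r$, we obtain
\[
 \|G_+\|_*^2\leq\int_{\R^3}(1+|x|)\big(|\nabla v_0|^2+|v_1|^2\big)dx.
\]
Thus smooth compactly supported truncations of Schwartz data converge in the required norm.
\end{proof}

\end{document}
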